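\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bm}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\ol}[1]{{\overline{#1}}}

\begin{document}

\title[Finite aspherical complexes without free subgroups]
{A non-amenable group of type $F$ with no noncyclic free subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite aspherical complex whose fundamental group is not amenable
and has no noncyclic free subgroup. Thus the Tits alternative fails for groups of
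type $F$, and for fundamental groups of compact aspherical manifolds with boundary.
The group is an ascending HNN extension of a limit of small cancellation quotients.
Each relator of the limit is derived exactly once from finitely many relations,
by a machine built from solvable groups.
\end{abstract}

\maketitle

The aim of this paper is to show that the Tits alternative fails for finite
aspherical complexes. A group is of \emph{type $F$} if it is the fundamental group
of such a complex. Davis and Hillman classified the compact aspherical 4-manifolds
with elementary amenable fundamental group, and asked how far this hypothesis can be
relaxed. They observed that every known group of type $F$ is either virtually
solvable or has a noncyclic free subgroup \cite[\S7]{DH}. Groups without such
subgroups have since become more prominent in that subject, since the disc embedding
theorem has been shown to fail for all other groups \cite{OAI2}.

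The von Neumann--Day problem asks for a non-amenable group with no noncyclic free
subgroup. The first examples, due to Ol'shanskii \cite{Ol80} and Adian \cite{Ad},
are given by infinite presentations. Finitely presented examples were found by
Ol'shanskii and Sapir \cite{OS} and by Ivanov \cite{Iv}, and a torsion-free one by
Lodha and Moore \cite{LM}, following Monod \cite{Mo}. The Lodha--Moore group is of
type $F_\infty$ \cite{Lo}. So is Thompson's group \cite{BG}, whose non-amenability
was proved recently \cite{OAI1}. Each of these finitely presented groups has torsion
or contains $\Z^\infty$, and so has infinite cohomological dimension.

\begin{maintheorem}\label{A}
There is a non-amenable group of type $F$ with no noncyclic free subgroup.
\end{maintheorem}

In particular the group is not virtually solvable. Taking a regular neighbourhood
of the complex gives a compact aspherical smooth manifold with this fundamental
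group, in every sufficiently large dimension. Theorem \ref{A} follows from a more
precise statement.

\begin{maintheorem}\label{B}
There are a $2$-generator group $H$ and an injective endomorphism $\varphi$ of $H$
such that
\begin{enumerate}
\item $H$ has no noncyclic free subgroup;
\item $H$ has an infinite subgroup with property $(T)$;
\item the ascending HNN extension $G=H*_\varphi$ is of type $F$.
\end{enumerate}
\end{maintheorem}

The plan of using an ascending HNN extension, in which a machine inside the group
imposes infinitely many relations on a smaller copy of the group, is due to
Ol'shanskii and Sapir \cite{OS}. Sapir \cite{Sa} made Higman's embedding theorem
compatible with asphericity. Free subgroups are killed by iterated small
cancellation, as in \cite{Ol93,Os}. There are two obstacles to combining these ideas.

Firstly, the usual machines contain products of $\Z$ with a free group. Each
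relation imposed on the free factor then creates a 3-cell. We use instead the
relations $y_1^n\cdots y_\ell^n=1$ of Bestvina--Brady groups \cite{BB,DL,Le}, and
derive them from solvable groups in which the $y_i$ generate malnormal subgroups.

Secondly, a redundant relator also creates a 3-cell, so the machine must list an
independent set of relators. For this it has to solve the word problem of the group
that it is defining. This is possible because we arrange that a relation of length
$L$ in $H$ depends only on relations of length at most $L/2$ in $\varphi(H)$.

The paper is arranged as follows. In \S1 we isolate the geometric properties to be
carried through the induction. We show in \S2 that they pass to small cancellation
quotients, and in \S3 we control distortion. The machine is built in \S4 and \S5,
and its program is written in \S6. Theorems \ref{A} and \ref{B} are proved in \S7.
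Our complex has large dimension, and the last section says what remains open.

\section{Notation and terminology}

We write $\|g\|$ for word length in a given finite generating set, and $(x|y)_z$
for the Gromov product. Hyperbolicity refers to the four point condition. If $Y$ is
a quasi-geodesic line then $d_Y(x,y)$ is the distance between the projections of
$x$ and $y$ to $Y$. Geodesics $[x,y]$ and $[x',y']$ \emph{overlap by $R$} if, after
possibly exchanging $x'$ and $y'$,
\[ d(x,y)+d(x',y')-d(x,x')-d(y,y')\geq 2R. \]
Up to a bounded error, this means that they travel together for a distance $R$.

Let $\Gamma$ be a group with a finite generating set and finitely many subgroups,
the \emph{vertex groups}, each generated by some of the generators. One of them,
$V$, is the \emph{main} vertex group. The others are finitely presented solvable
groups with solvable word problem.

The \emph{letters} are the generators, the elements of the solvable vertex groups,
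and the \emph{$V$-letters}, which are words in the generators of $V$ regarded as
single symbols. Letters of the first two kinds are \emph{light}, and their
\emph{size} is 1 or their length in the vertex group. We are also given a computable
set of light $V$-letters, including the generators of $V$. These have prescribed
sizes, with finitely many of each size, and length at most their size plus 1. Any
word in the generators of $V$ may also be used as a \emph{heavy} $V$-letter, whose
size is its length.

For a word $p$ in letters, its \emph{count} $\#p$ is the number of letters, and
$|p|$ is the sum of their sizes. Let $(X,d)$ be the Cayley graph with respect to all
letters. We say that $\Gamma$ is \emph{framed} if we are given an integer $C$, an
increasing computable function $f$, and a computable set of \emph{defining
relators}, each a word in at most $C$ light letters, such that the following hold.
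\begin{enumerate}
\item[(F1)] $X$ is $C$-hyperbolic.
\item[(F2)] A subgroup with no loxodromic element is conjugate into a vertex group.
If $u\neq1$ lies in a vertex group then $(x|ux)_1\leq C$ for all $x\in\Gamma$.
\item[(F3)] If $[x,y]$ and $[x',y']$ overlap by $C$ then
$\|x^{-1}x'\|\leq f(\|x^{-1}y\|+\|x'^{-1}y'\|)$.
\item[(F4)] Each $g$ is represented by a word $p$ with $\#p\leq C\,d(1,g)$ and
$|p|\leq f(\|g\|)$. If $g\in V$ we may take $p$ to be one $V$-letter.
\item[(F5)] Each word $p$ representing 1 bounds a van Kampen diagram with at most
$C\#p$ edges, each of size at most $f(|p|)$. Each cell is a defining relator or a
relation among the letters of one vertex group.
\end{enumerate}

The \emph{data} of the frame are $C$, $f$, the letters, the defining relators and
the solvable vertex groups. They do \emph{not} include the relations of $V$.
A \emph{constant} is a number computable from the data, and \emph{bounded} means
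bounded by a constant. A word or diagram constructed from given words is
\emph{tame} if its size is at most a function of their sizes which is computable
from the data. All our estimates are thus uniform in $V$.

We use without comment the Morse lemma, the local-to-global principle for
quasi-geodesics, and the deduction of hyperbolicity from a linear isoperimetric
inequality. The constants in these results are explicit \cite[III.H]{BH}.

Two $V$-cells of a diagram with a common edge may be merged, since the outer
boundary of their union is a relation of $V$. So we may assume that all heavy edges
lie on the boundary of the diagram. The next lemma is a form of Osin's lemma on
isolated components; compare \cite[\S4]{DGO}.

\begin{lemma}\label{isolated}
Let $p$ be a path with both ends in a coset of $V$ and with no heavy edge in that
coset. Then $p$ is equal to a tame word in at most $2C(\#p+1)$ light $V$-letters.
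\end{lemma}

\begin{proof}
By (F4), $p$ is equal to a tame heavy letter $a$. In a diagram for $pa^{-1}$ the
edge $a$ cannot be matched with an edge of $p$. So it lies on a $V$-cell, whose other
edges are light.
\end{proof}

\begin{lemma}\label{freeproduct}
Consider a finite free product in which one factor is $V$, or a framed group with
main vertex group $V$. Suppose that each other factor is a solvable vertex group or a
given torsion-free hyperbolic group. Then the product is framed, with computable data.
\end{lemma}

\begin{proof}
The Cayley graph is a tree of copies of those of the factors, joined at cut points.
So (F1), (F4) and (F5) follow from the normal form, and (F2) from the Kurosh theorem.
Two geodesics with a long overlap either pass through a common cut point, which is
at tame distance from their ends, or have a long overlap in one factor. In the
latter case (F3) for that factor applies. It holds in a hyperbolic factor because
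the Cayley graph of that factor is locally finite.
\end{proof}

\section{Small cancellation quotients}

Let $\Gamma$ be framed, and let $\cR$ be a computable set of words in light letters.
The translates of the paths $\rho^\infty$, for $\rho\in\cR$, are called \emph{lines}.
We write $\rho_Y$ for the conjugate of $\rho$ which translates the line $Y$. We call
$\cR$ a \emph{$(\kappa,D,T)$-family}, where $D\geq1$, if:
\begin{enumerate}
\item[(S1)] a subpath of a line with ends at distance $s$ has count at most
$\kappa(s+1)$;
\item[(S2)] each $\rho$ has stable translation length in $[T,T+D]$;
\item[(S3)] if the projection of $\gamma\rho^\infty$ to $\rho'^\infty$ has diameter
greater than $D$, then $\rho=\rho'$ and $\gamma\in\langle\rho\rangle$;
\item[(S4)] if $d_Y(x,y)\geq T/100$ then the relator of $Y$ has size at most
$f(\|x^{-1}y\|)$.
\end{enumerate}
For finite $\cR$ the last condition holds after enlarging $f$.

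In this section $O(D)$ denotes a quantity at most $cD$, where $c$ is computable from
$C$ and $\kappa$. We assume that $T/D$ is larger than such a number. Let $\cN$ be
the normal closure of $\cR$. Bars denote images in $\ol\Gamma=\Gamma/\cN$, and
$(\ol X,\ol d)$ is its Cayley graph for the same letters.

\begin{theorem}\label{SC}
$(1)$ If $1\neq n\in\cN$ and $x\in X$ then $d_Y(x,nx)\geq T-O(D)$ for some line $Y$.

$(2)$ The group $\cN$ has a free basis consisting of $\rho_Y$ for one line $Y$ in
each $\cN$-orbit.
\end{theorem}

This is a standard part of Gromov's theory of rotating families. It is applied after
rescaling $X$ and coning off the lines, and $X$ need not be proper
\cite[\S5]{DGO}. Part (1) is the Greendlinger lemma, in the form given in
\cite[\S3.2]{Co}; see also \cite[\S2.6]{CFH}. By \cite[Theorem 5.3]{DGO}, $\cN$ is
the free product of some of the groups $\langle\rho_Y\rangle$. These are not
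conjugate in $\cN$. No orbit $\cN Y$ is missed, for otherwise (1), applied to
$\rho_Y$ and the family of orbits which do occur, would contradict (S3).

Three consequences will be used repeatedly.
\begin{enumerate}
\item[(C1)] A word of count at most $T/2$ which is trivial in $\ol\Gamma$ is trivial
in $\Gamma$. In particular the vertex groups embed in $\ol\Gamma$.
\item[(C2)] Attaching one 2-cell to a $K(\Gamma,1)$ for each $\rho\in\cR$ gives a
$K(\ol\Gamma,1)$. Indeed its universal cover is obtained from a $K(\cN,1)$ by
attaching discs along a free basis.
\item[(C3)] If $d_Y(x,y)\geq T/100$ then $x^{-1}\rho_Yx$ is tame in terms of
$x^{-1}y$. So is $x^{-1}z$, for the vertices $z$ of $Y$ within one period of the
projection of $x$. This follows from (S4) and (F3).
\end{enumerate}

A geodesic $[x,y]$ in $X$ is \emph{reduced} if $d_Y(x,y)\leq0.7T$ for every line
$Y$. For a lift of a geodesic of $\ol X$ we have $d_Y\leq T/2+O(D)$.

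\begin{lemma}\label{lift}
Let $\sigma$ and $\sigma'$ be subsegments of reduced geodesics.

$(1)$ If the ends of $\ol\sigma$ are within $r$ of each other then $\sigma$ has
length less than $100r+10T$.

$(2)$ Suppose that corresponding ends of $\ol\sigma$ and $\ol\sigma'$ are within
$r$, and that $\sigma$ is long enough, computably in terms of $r$, $T$ and $R$. Then
for some $n\in\cN$ either $\sigma$ and $n\sigma'$ overlap by $R$, or both have
projections of diameter at least $T/100$ to one line.
\end{lemma}

\begin{proof}
In (1) let $\sigma'$ be a point, and suppose that $\sigma$ is longer than stated.
Choose vertices $p\in\sigma$ and $p'\in\sigma'$ minimizing
\[ \ol d(\ol p,\ol p')+\tfrac1{10}\big(d(p,\sigma_-)+d(p',\sigma'_-)\big), \]
where $\sigma_-$ and $\sigma'_-$ are the initial points. Choose $q,q'$ in the same
way at the terminal points. These four vertices are within $10r$ of the ends. In (2)
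the segment $\sigma'$ is long, by (1), and so $p'$ precedes $q'$.

Join $\ol p'$ to $\ol p$ and $\ol q$ to $\ol q'$ by geodesics, the
\emph{connectors}. Lift the quadrilateral $\ol p'\ol p\,\ol q\,\ol q'\ol p'$ to a
path from $z$ to $nz$. If $n=1$ we get a contradiction in (1) and an overlap in (2).
Otherwise let $Y$ be given by Theorem \ref{SC}. Let $a,b,a',b'$ be the signed
displacements along $Y$ of the four sides, in order. Their sum is at least $T-O(D)$.

If $|b|,|b'|\geq T/100$ we are done, so assume that one is smaller. The connectors
cannot both pass near $Y$, since then $d(p,q)\leq2r+2T$. Hence one of $a,a'$ is
$O(D)$. The other is at least $0.28T$, and its sum with one of $b,b'$ is at least
$0.99T-O(D)$.

Suppose that the large terms are $a$ and $b$. Let $p_1\in\sigma$ be near the point
of $Y$ at distance $\min(a+b,T)$ from the projection of $z$, and put $s=d(p,Y)$.
Going round the other side of the relator shows that replacing $p$ by $p_1$ changes
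the minimized quantity by at most
\[ -a-s+T/100+(s+T)/10+O(D)<0. \]
This is a contradiction. The pairs $(b,a')$ and $(a',b')$ are excluded in the same way.

The pair $(a,b')$ remains, and it occurs only in (2). Here $p$ is within $r+O(D)$ of
$Y$. The lift of $\sigma'$ starts within $r$ of $q$ and passes within $T$ of the
projection of $p$. So it has a long overlap with $\sigma$.
\end{proof}

\begin{proposition}\label{inherit}
The group $\ol\Gamma$ is framed, with $\cR$ added to the defining relators. Its data
are computable from those of $\Gamma$ and $\cR$ and a bound on $T$. In $(F5)$ the
diagram may be chosen to have at most $C_0\#p$ edges and at most $4\#p/T$ cells from
$\cR$, where $C_0$ depends only on $C$ and $\kappa$.
\end{proposition}

\begin{proof}
(F5) and (F1). Let $p$ be trivial in $\ol\Gamma$. Suppose that some subword has count
more than $2C$ times the distance in $X$ between its ends. Replace it by a word from
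(F4), which is less than half as long, and fill the difference by (F5).

If there is no such subword then $p$ is a quasi-geodesic from 1 to some $n\in\cN$.
Unless $p$ is empty, Theorem \ref{SC} gives a subword, of count between $T/2$ and
$4CT$, whose ends are $O(D)$-close to vertices $y$ and $\rho_Y^{\pm1}y$ of a line.
By (C3) and (F4) it is equal in $\Gamma$ to $c\rho'c'$, where $\rho'$ is a cyclic
permutation of a relator or its inverse, and $c,c'$ are tame words of count $O(D)$.
Replace it by $cc'$.

Each move adds a number of edges proportional to the drop in count, and there are at
most $\#p$ moves. This proves the last assertion and (F5). The linear isoperimetric
inequality gives (F1).

(F4). Start with any lift $g$ of $\ol g$. If $[1,g]$ is not reduced, then $d(1,g)$
drops on multiplying by a suitable $\rho_Y^{\pm1}$, which is tame by (C3). Hence
$\ol g$ has a tame reduced lift. Apply (F4) to it and use Lemma \ref{lift}(1). If
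$\ol g\in V$ then this lift lies in $V$, by Theorem \ref{SC}(1).

(F3). Lift the two pairs to tame reduced geodesics. Their images are
quasi-geodesics, so a long overlap in $\ol X$ lets us apply Lemma \ref{lift}(2). In
the first case use (F3) in $\Gamma$. In the second, (C3) puts both $\ol x$ and
$\ol x'$ at tame distance from one tame relator loop.

(F2). Let $u\neq1$ lie in a vertex group, and let $x$ be a shortest lift of $\ol x$.
The geodesic $[x,ux]$ is close to $[x,1]\cup[1,ux]$. No line $Y$ follows both halves
for more than $O(D)$, for then $Y$ and $uY$ would violate (S3). So $[x,ux]$ is
reduced. Its image is a quasi-geodesic passing near 1, which bounds
$(\ol x|\ol u\,\ol x)_1$.

Next let $\ol g\neq1$. Among the lifts of its conjugates choose $g$ with $m=d(1,g)$
least, and suppose that $g$ is loxodromic. We claim that every $[1,g^j]$ is reduced,
so that $\ol g$ is loxodromic. Suppose that $Y$ follows it for $0.7T$. If
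$m\leq T/10$ then $g$ moves each point of $[1,g^j]$ by at most $m+O(D)$. If $m>T/10$
then a geodesic word for $g$ has powers which are $m$-local geodesics in $\ol X$, and
this forces $m<0.6T$. In both cases $Y$ and $gY$ travel together for at least
$T/10-O(D)$. So $g\in\cN$, a contradiction. Thus each element of $\ol\Gamma$ is
loxodromic or conjugate into a vertex group.

Finally let $\Phi\neq1$ be a subgroup with no loxodromic element. We may assume that
it contains some $u\neq1$ from a vertex group. Let $x$ be a shortest lift of an
element of $\Phi$. If $d(1,x)$ exceeds a certain $O(D)$ then $u\cdot xux^{-1}$ is
loxodromic, and its axis is close to a concatenation of translates of $[1,x]$. As
above, no line follows both sides of a corner for more than $O(D)$. So the axis is
reduced, and $\Phi$ has a loxodromic element. Therefore $\Phi$ lies in a ball of
radius $O(D)$. By (C1) it lifts to a subgroup of $\Gamma$ with bounded orbits, and so
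is conjugate into a vertex group.
\end{proof}

\begin{lemma}\label{relator}
Let $g$ and $u$ be words of length at most $m$ in the generators, where $g$ has
stable translation length at least $1$. From $m$ and the data one can compute $j_0$,
$\kappa$ and $N$ with the following property. If $ug^ju^{-1}\neq g^{\pm j}$ for
$1\leq j\leq j_0$, then for each $h\geq10$ the word
\[ \rho=ug^{(h+1)N}\,ug^{(h+2)N}\cdots ug^{2hN} \]
forms a $(\kappa,D,T)$-family, with $D=20hNm$ and $T\geq h^2N$.
\end{lemma}

\begin{proof}
Here ``bounded'' allows dependence on $m$, but not on $h$ or $N$. The translates of
$\langle g\rangle$ are uniform quasi-geodesics. Suppose that $\langle g\rangle$ and
$\gamma\langle g\rangle$ have a long overlap. After multiplying $\gamma$ on each side
by powers of $g$, (F3) bounds $\|g^{-i}\gamma g^{\pm i}\|$ for many consecutive $i$,
with a fixed sign. Two of these elements coincide, so
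$\gamma g^j\gamma^{-1}=g^{\pm j}$ for some bounded $j$. Let $j_0$ be this bound. Thus
two translates either have bounded overlap or are \emph{parallel}, that is, at
bounded Hausdorff distance.

The path $Y=\rho^\infty$ consists of long segments on such translates, and
consecutive ones are not parallel. For $N$ large this gives (S1) and the bound on $T$.

If $\gamma Y$ follows $Y$ for more than $D$ then five consecutive segments of
$\gamma Y$ follow $Y$. Each is parallel to a segment of $Y$, and has the same ends up
to a bounded error. For $N$ large the length of a segment determines its index modulo
$h$. So after multiplying by a power of $\rho$, the element $\gamma$ preserves the
parallel classes of three consecutive segments. All powers of $\gamma$ then move the
two corners between them a bounded distance. These corners are far apart, so
$\gamma=1$ by (F2).
\end{proof}

\section{Distortion of the main vertex group}

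A \emph{cost} is a computable function from light letters to positive integers,
with a known maximum. We extend it additively to words. Let $\alpha$ be a cost on
all light letters and $\beta$ a cost on light $V$-letters. A framed group has
\emph{distortion $(\theta;\alpha,\beta)$} if the following hold for every word $p$ in
light letters.
\begin{enumerate}
\item[(U)] If $p$ represents an element of $V$, then it is equal to a tame word in
light $V$-letters of $\beta$-cost at most $\theta\alpha(p)$.
\item[(R)] If $p$ represents 1, then it bounds a tame diagram in light letters, with
cells as in (F5), in which each $V$-cell has $\beta$-cost at most $4\theta\alpha(p)$.
\end{enumerate}
By Lemma \ref{isolated} and (F5), every framed group has distortion $(4C;1,1)$. We
shall show that two operations increase $\theta$ by an arbitrarily small factor.

For the first we use a theorem of Klein, Plotkin and Rao \cite{KPR}. From a planar
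graph with $m$ edges one can delete at most $cm/R$ edges, where $c$ is absolute, so
that any two vertices in a remaining component are within $R$ in the original graph.

\begin{lemma}\label{perturb}
Let $\Gamma$ have distortion $(\theta;\alpha,\beta)$, and let $\varepsilon>0$. If
$\cR$ is a finite $(\kappa,D,T)$-family and $T/D$ is large enough, computably in
terms of $C$, $\kappa$, $\varepsilon$ and $\max\alpha$, then $\ol\Gamma$ has
distortion $((1+\varepsilon)\theta;\alpha,\beta)$.
\end{lemma}

\begin{proof}
Take the diagram for $p$ given by Proposition \ref{inherit}, with all edges light.
Apply the theorem just quoted to the dual graph of the cells which are not from
$\cR$. This divides those cells into regions whose images in $\ol X$ have diameter at
most $r=C(R+1)$. If $r<T/10$, the boundary cycles of the regions are relations of
$\Gamma$.

Such a cycle consists of edges of $p$, deleted edges, and edges of $\cR$-cells. By
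Theorem \ref{SC}(1) and (S1), an $\cR$-cell has at most $2\kappa(r+1)+1$ edges in a
set of diameter $r$. So the count of the cycle, apart from edges of $p$, is at most
\[ \big(2cC_0/R+4(2\kappa(r+1)+1)/T\big)\,\#p. \]
Choosing $R$ and then $T$ large, the cycle has cost at most
$(1+\varepsilon)\alpha(p)$. Refilling the outermost cycles by (R) for $\Gamma$ proves
(R) for $\ol\Gamma$.

For (U), argue in the same way with $pa^{-1}$, where $a$ is a tame heavy letter. The
boundary of the region containing the edge $a$ gives a light word of cost at most
$(1+\varepsilon)\alpha(p)$ which is equal to $a$ in $\Gamma$.
\end{proof}

The second operation makes large letters more expensive. Let $\alpha[a,N]$ be the
cost which is $\max(\alpha,a)$ on letters of size greater than $N$, and $\alpha$ on
the others.

\begin{lemma}\label{raise}
Let $\Gamma$ have distortion $(\theta;\alpha,\beta)$. Given $\varepsilon>0$ and $b$,
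one can compute $a$ with the following property. For each $N$ one can compute $N'$
such that $\Gamma$ has distortion $((1+\varepsilon)\theta;\alpha[a,N],\beta[b,N'])$.
\end{lemma}

It is important that $a$ does not depend on $N$.

\begin{proof}
Write $\alpha'$ and $\beta'$ for the new costs, and assume that $b\geq\max\beta$.

Call a path \emph{taut} if each subpath has count at most $2C$ times the distance
between its ends, and the path meets each coset of $V$ in at most a vertex or one
$V$-letter. By (F4), any word may be replaced by a tame taut one. Fix a coset $v$.
A \emph{foot} of $x$ is the first vertex in $v$ of a tame taut path from $x$ to $v$.
For $z,z'\in v$ write $z\approx z'$ if $z^{-1}z'$ is a tame word in boundedly many
light $V$-letters.

\emph{Step 1. If a tame taut path $q$ from $x$ to $y$ misses $v$, then any feet of
$x$ and $y$ satisfy $z_x\approx z_y$.}
The path $q$ and the paths to the two feet form a thin triangle. Go back from $z_x$
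towards $x$ for a large constant distance, or until reaching $x$. From there we can
cross to one of the other two sides by a tame word of bounded count which misses $v$.
Do the same from $z_y$. Following $q$ between the two crossings if necessary, we get
a path of bounded count from $z_x$ to $z_y$ with no edge in $v$. Now apply
Lemma \ref{isolated}. In particular any two feet of one point are related by $\approx$.

\emph{Step 2. If $p$ is a light path from $x$ to $y$, then $z_x^{-1}z_y$ is a tame
light word of $\beta'$-cost at most $(1+\varepsilon/2)\theta\alpha'(p)+B$, where $B$
does not depend on $a$ or $N$.}
Suppose that $p$ has $m$ letters of size greater than $N$, and make each of them a
\emph{piece}. Cut each stretch between them into pieces of $\ell_1$ letters and at
most one shorter piece. Group the pieces of each stretch into \emph{blocks} of
$\ell_2$ pieces and at most one shorter block. For each piece choose a taut path with
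the same ends, tame in terms of the piece alone. Call a piece of a block
\emph{active} if this path meets $v$.

Across an inactive piece or a single large letter the feet are related by $\approx$,
by Step 1 and Lemma \ref{isolated}. The ends of an active piece are joined to their
feet by parts of its taut path. By Lemma \ref{isolated} these parts may be written as
light words, of $\alpha$-cost at most a number $c(\ell_1)$ independent of $N$.

In each block apply (U) to the path which runs from a foot to the start of the first
active piece, along $p$ to the end of the last, and back to a foot. The size of this
path is bounded in terms of $\ell_1$, $\ell_2$ and $N$. So for $N'$ large, $\beta'$
agrees with $\beta$ on the resulting word. Altogether $z_x^{-1}z_y$ has $\beta'$-cost
at most
\[ \theta\alpha(p)+B_0b\Big(\frac{\#p}{\ell_1}+2m+1\Big)
+2\theta c(\ell_1)\Big(\frac{\#p}{\ell_1\ell_2}+m+1\Big), \]
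for a constant $B_0$. Since $\alpha'(p)\geq\max(\alpha(p),\#p,am)$, the claim follows
on choosing $\ell_1$, $\ell_2$ and $a$ large, in this order.

\emph{Step 3.}
Step 2 gives (U) for the new costs, up to an additive term. For (R), join the base
point to each vertex $x_i$ of the loop $p$ by a tame taut path $q_i$. Cut the region
between $q_i$ and $q_{i+1}$ into quadrilaterals of bounded count by tame taut paths,
and fill these by (F5).

The ends of a heavy edge on $q_i$ are feet, in its coset, of 1 and $x_i$. The ends of
a heavy edge on a cross path are feet of points of $q_i$ and $q_{i+1}$. By Step 1
these are related by $\approx$ to feet of 1, $x_i$ or $x_{i+1}$. So Step 2 replaces
every heavy edge by a light word of cost at most
$(1+\varepsilon/2)\theta\alpha'(p)$ plus a constant. A $V$-cell has at most four heavy
edges and boundedly many light ones. This gives (R) up to an additive term.

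The additive terms are absorbed once $\alpha'(p)\geq L_0$, for some $L_0$ independent
of $a$ and $N$. Enlarge $a$ so that $a\geq L_0$. A word with $\alpha'(p)<L_0$ then
has size at most $NL_0$. For such words the old (U) and (R) give the result, after
enlarging $N'$.
\end{proof}

\section{A polyhedron and some solvable groups}

The objects in this section are fixed once and for all, so that numbers which depend
only on them may be built into a program. The letter $E$ denotes $\Z$ or $\Z^2$.

By Andreev's theorem \cite{An} there is a right-angled hyperbolic polyhedron $P_1$ of
finite volume with the following faces. A hexagon is adjacent to a cycle of faces
$h_1,\dots,h_6$. There is a second cycle $g_1,\dots,g_6$, with $g_i$ adjacent to
$h_i$, and one more face adjacent to $g_1$, $g_3$ and $g_5$. The hexagon is compact,
and the nine vertices not on it are ideal.

Reflections in the $h_i$ tile the plane of the hexagon. Let $\Delta$ be the
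intersection of the half-planes of this tiling which contain a large round disc. It
lies within a uniform distance of that disc. The copies of $P_1$ over $\Delta$ form a
right-angled polyhedron with one compact face $\Delta$, and all other vertices ideal.

Near $\Delta$ the metric is $ds^2+\cosh^2s\,g_\Delta$, on a collar whose width does
not depend on $\Delta$. In a cusp it is $ds^2+e^{2s}g$, with $g$ a flat rectangle. In
each case continue the warping function inwards, in a $C^1$ manner, by a multiple of
$\sinh\lambda(s-s_0)$, for a small $\lambda>0$. This replaces $\Delta$ and the cusps
by cone points, as in \cite{MS,FM}. Call the resulting compact 3-cell $P$.

Let $\Sigma$ be the cell structure on $S^2$ dual to $\partial P$. The faces $\ff$ of
$\Sigma$ correspond to the cone points. The \emph{top} face corresponds to $\Delta$
and all the others are squares. So the top face has an even number $2k$ of sides, and
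the vertices of $\Sigma$ can be coloured alternately black and white. Let
$\sigma_\ff$ be the slope of the warping function at the cone point $\ff$. For the
top face it does not depend on $\Delta$.

Let $\cA_\ff$ be the graph product over the boundary cycle of $\ff$, with a copy
$\{v(n):n\in E\}$ of $E$ at each vertex $v$. It is the set of chambers of a
$CAT(0)$ right-angled building, whose chambers are copies of $\Delta$ or of the
rectangle \cite{Da}. Call $a\in\cA_\ff$ \emph{short} if the chambers $1$ and $a$ are
within distance $2\pi/\sigma_\ff$.

Short elements have boundedly many syllables. Since $\Delta$ is close to a round
disc, there is $t_0$, independent of $\Delta$, such that a short element for the top
face has at most $t_0$ syllables, all from an arc of at most $t_0$ edges. Now fix
$\Delta$ so large that $k\geq3t_0$ and $k$ exceeds the absolute constant needed in
Lemma \ref{names} below. Then fix $r\geq10(t_0+2)^3$, also larger than the number of
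syllables of any short element plus 2.

Put $\lambda(n)=3^{n_1}5^{n_2}$ for $n\in\Z^2$, and $\lambda(n)=3^n$ for $n\in\Z$.
Take coefficients in $\Z[1/15]$ or $\Z[1/3]$ accordingly. Consider polynomials in
noncommuting variables $z_{j,i}$, with $j\leq r$ and $i\leq4r$, modulo monomials of
degree greater than $2r$. Let $\mathfrak m$ be the augmentation ideal, and let $E$ act
by $\delta_n(z_{j,i})=\lambda(n)^iz_{j,i}$. Define
\[ U=1+2\mathfrak m,\qquad S=U\rtimes E,\qquad \Lambda=(U\times U)\rtimes E
\leq S\times S. \]
The groups $S$ and $\Lambda$ are obtained from finitely generated torsion-free
nilpotent groups by one or two ascending HNN extensions. So they are solvable and of
type $F$, and they have solvable word problem. Let $r_1$ bound their derived length.

Put $Q_j=1+\sum_iz_{j,i}$ and $\varsigma_j(n)=Q_j\delta_nQ_j^{-1}$. This element lies
in $S$, since $\delta_n$ is the identity modulo 2.

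\begin{lemma}\label{solvable}
$(1)$ Let $1\leq m\leq r$. A product $\varsigma_{j_1}(n_1)\cdots\varsigma_{j_m}(n_m)$,
with all $n_i\neq0$ and $j_i\neq j_{i+1}$, is nontrivial. The $n_i$ are bounded by a
computable function of its length in $S$.

$(2)$ If $j\neq j'$ or $g\notin\varsigma_j(E)$, then the equation
$\varsigma_j(n)\,g\,\varsigma_{j'}(n')=g'$ has at most one solution $(n,n')$. It is
computably bounded in terms of $g$ and $g'$.
\end{lemma}

\begin{proof}
(1) Let $p_0=0,p_1,\dots,p_m$ be the partial sums of the $n_i$, and put
$\eta_{j,p}=\delta_p(Q_j)-1$. The $U$-component of the product is
\[ \prod_{i=1}^m(1+\eta_{j_i,p_{i-1}})(1+\eta_{j_i,p_i})^{-1}. \]
The distinct $\eta_{j,p}$ occurring are linearly independent, by Vandermonde's
determinant, and adjacent factors involve different ones. As in Magnus's embedding,
the product of these $2m$ elements in order has coefficient $\pm1$. This proves
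nontriviality.

Now consider the coefficient of the corresponding monomial in the $z_{j,i}$, as a
function of the index $i$ in one position. It is a combination of at most $r+1$
sequences $\lambda(p)^i$. By Vandermonde again, for a suitable choice of the other
indices the value of $p$ at that position occurs with nonzero coefficient. So
$\lambda(p)$ is a root of the shortest linear recurrence satisfied by $4r$
coefficients of the given element. This leaves a computable finite list of
possibilities.

(2) Write $g=u\delta_p$ and $g'=u'\delta_{p'}$. The equation says that $n+p+n'=p'$
and $\delta_n(v)=v'$, where $v=Q_j^{-1}u\,\delta_p(Q_{j'})$ and
$v'=Q_j^{-1}u'\delta_{p'}(Q_{j'})$. The hypothesis gives $v\neq1$; if $j\neq j'$ this
is seen modulo 2. Any nonzero coefficient of $v-1$ then determines $\lambda(n)$.
\end{proof}

For a square face, number its black vertices $1,2$ and its white vertices $1,2$. To
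the edge $e$ from the black vertex $i$ to the white vertex $j$ assign
\[ y_e(n)=(\varsigma_i(n),\varsigma_j(n))\in\Lambda. \]
Reversing an edge inverts $y_e(n)$. The product of the $y_e(n)$ around the square is
1, for every $n$. Lemma \ref{solvable}(2) holds also for the four subgroups
$y_e(E)$. In particular they form a malnormal family in $\Lambda$.

\section{Deriving the relations}

Consider a program which runs for ever. At each step $\tau$ it may \emph{announce} a
nonempty word $w_\tau$ in two letters, of length at most $\tau$. Otherwise $w_\tau$
is empty. A group $A=\langle a_1,a_2\rangle$ is \emph{admissible} if every
$w_\tau(a_1,a_2)$ is trivial in $A$.

Given a finite set of \emph{states}, a \emph{configuration} is a pair $\xi=(q,\bm)$,
where $q$ is a state and $\bm\in\Z^2$ has odd coordinates. Its \emph{size} is the
$\ell^1$-norm of $\bm$. A \emph{rule} is a family of arrows
\[ (q,\bm_0+Bn)\longrightarrow(q',\bm_0'+B'n),\qquad n\in E, \]
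where $q\neq q'$ and $B,B':E\to\Z^2$ are injective. All its arrows have the same
label $a\in\{1,a_1^{\pm1},a_2^{\pm1}\}$. We encode registers by prime powers, following
Minsky and Conway \cite{Con}.

\begin{lemma}\label{machine}
From the program one can compute finitely many states and rules, including one
\emph{return} rule with label $1$, such that the following hold.
\begin{enumerate}
\item At most one arrow leaves each configuration. Each component has a
distinguished \emph{root}, to which all its configurations lead, and the set of roots
is decidable.
\item A root has no outgoing arrow, unless it lies on a cycle, in which case its
arrow is a return arrow. The cycles correspond bijectively to the steps $\tau$ with
$w_\tau$ nonempty, and the label of the cycle is $w_\tau$.
\item There are computable words $\omega(\xi)$, empty at roots, with
$\omega(\xi)=a\,\omega(\xi')$ for each non-return arrow $\xi\to\xi'$ labelled $a$.
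For a return arrow, $\omega(\xi)$ is empty and $\omega(\xi')$ is empty or some $w_\tau$.
\item The length of $\omega(\xi)$ is at most $1$ more than that of some $w_\tau$, with
$\tau$ at most the size of $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $j$th letter of $w_\tau$ is a primitive recursive function of $(\tau,j)$. So it
is computed by a loop program \cite{MR}, and such a program halts from every
configuration. Write $\bm=(m,m_0)$. Store the registers as the exponents in $m$ of
finitely many odd primes, the first being 3, and never change $m_0$.

The machine first rejects unless all registers but the first are zero. Let $\tau$ be
the value of the first. For $j=1,2,\dots$ it computes and prints the $j$th letter of
$w_\tau$. When there are none left it rejects if $w_\tau$ was empty. Otherwise it
clears all registers and accepts.

The register $\tau$ is read by transferring it to a spare register, one unit per
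instruction, and back. So the sum of these two is constant until the final clearing.
Each pass of the main loop starts by restoring $\tau$ and clearing the work registers.
Hence from any configuration $\xi$ the machine halts, after printing at most one
arbitrary letter and then a terminal segment of one $w_\tau$, with $\tau\leq|m|$. Let
$\omega(\xi)$ be the word printed.

Each instruction multiplies $m$ by a rational number on a residue class, and so gives
finitely many rules. Insert idle states to ensure that $q\neq q'$. The return rule is
$(\mathrm{accept},1,m_0)\to(\mathrm{start},m_0,m_0)$, for odd $m_0$.

Since $m_0$ is constant, a component has at most one return arrow. The run from
$(\mathrm{start},m_0,m_0)$ ends at $(\mathrm{accept},1,m_0)$ exactly when
$m_0=3^\tau$ and $w_\tau$ is nonempty. In that case take the accepting configuration
as the root. In every other component take the configuration with no outgoing arrow.
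\end{proof}

For each state $q$ and each $j\leq k$ take a copy $\{s_{q,j}(\bm)\}$ of $\Z^2$. We
call these the \emph{line groups}. The \emph{name} of $\xi=(q,\bm)$ is
\[ \nu(\xi)=s_{q,1}(\bm)\cdots s_{q,k}(\bm). \]
For admissible $A$, let $\Gamma_1^0(A)$ be the free product of $A$ and the line
groups, modulo the \emph{name relations} $\nu(\xi)=\omega(\xi)$. The main vertex group
is $A$. Its light letters are its generators and the words $\omega(\xi)$, to which we
give the size of $\xi$.

\begin{lemma}\label{names}
The name relations form a $(2,10,k)$-family. Hence, for $k$ larger than an absolute
constant, $\Gamma_1^0(A)$ is framed.
\end{lemma}

\begin{proof}
The lines are geodesics in the free product. Two lines whose projections have
diameter greater than 10 share several consecutive edges. Two consecutive syllables
$s_{q,j}(\bm)s_{q,j+1}(\bm)$ determine the relator, the position and the direction.
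This gives (S3). A geodesic containing such a syllable has word length at least the
size of $\xi$, which gives (S4). Now apply Lemma \ref{freeproduct} and
Proposition \ref{inherit}.
\end{proof}

Let $V$ be a quotient of $\Gamma_1^0(A)$ by words in the $r_1$th derived subgroup of
the free group on its generators. For each rule and each $n\in E$, the corresponding
arrow $\xi\to\xi'$ gives a relation
\[ W(n)=\nu(\xi)\nu(\xi')^{-1}a^{-1}=1 \]
in $V$. For the return rule this uses the admissibility of $A$.

Write $W(n)=\prod_{e=1}^{2k}x_e(n)c_e$, where $x_e$ is an injective homomorphism from
$E$ to a line group and $c_e$ does not depend on $n$. Put
\[ y_e(n)=(c_1\cdots c_{e-1})\,x_e(n)\,(c_1\cdots c_{e-1})^{-1}. \]
Then $y_1(n)\cdots y_{2k}(n)=W(n)W(0)^{-1}$.

For each rule take a copy of $\Sigma$. Assign these $y_e$ to the edges of its top
face, and put $G_\ff=V$ for that face. For each square face let $G_\ff$ be a new copy
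of $\Lambda$, called a \emph{tile}. Let $\Gamma(V)$ be the free product of $V$ and all
the tiles, modulo the relations which identify the two copies of $y_e(n)$, for each
edge $e$ and each $n$. These are its defining relators. The light $V$-letters are the
generators of $V$ and the elements of the line groups.

Let $\Theta$ be the wedge of the circles $a_1,a_2$ and a torus for each line group.
Form a finite complex $\Theta^+$ as follows. Add a finite $K(\Lambda,1)$ for each tile.
Then for each edge $e$ add a reduced cylinder on $K(E,1)$ joining the two copies of $y_e$.

\begin{proposition}\label{prism}
The group $\Gamma(V)$ is framed, with vertex groups $V$ and the tiles. Its data are
computable from the program.

A $K(\Gamma(V),1)$ is obtained from $K(V,1)\cup_\Theta\Theta^+$ by attaching one
$3$-cell for each rule and each $n\neq0$. The attaching sphere is the union of two
discs with boundary $y_1(n)\cdots y_{2k}(n)$, one in $K(V,1)$ and one in $\Theta^+$.
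\end{proposition}

\begin{proof}
\emph{Step 1: the links.}
Fix a rule, a face $\ff$ and a vertex $v_0$ of $\ff$. Let $p_v(n)\in G_\ff$ be the
product of the $y_e(n)$ along $\partial\ff$ from $v_0$ to $v$. The formula
\[ (\gamma,n)\cdot v(n')=\big(\gamma\,p_v(n)\,p_v(n+n')^{-1},\ n+n'\big) \]
defines a right action of $\cA_\ff$ on $G_\ff\times E$. If
$(\gamma,n)a=(\gamma',n')$, then $\gamma^{-1}\gamma'$ is obtained by writing
$v_0(n)\,a\,v_0(-n')$ as a product of elements $u(m)v(-m)$, with $u,v$ adjacent, and
replacing each by $y_{uv}(m)$. We claim the following.
\begin{enumerate}
\item[(G)] If $a$ is short, then the syllables of $a$ are computably bounded in terms
of $n$, $n'$ and the length of $\gamma^{-1}\gamma'$ in $G_\ff$. Moreover $a=1$ if
$(\gamma,n)=(\gamma',n')$.
\end{enumerate}

For a square, $\cA_\ff=(E*E)\times(E*E)$. The substitution is the restriction of the
map to $S\times S$ which sends black vertices to $(\varsigma_i(m),1)$ and white ones to
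$(1,\varsigma_j(-m))$. So Lemma \ref{solvable}(1) applies.

For the top face, take $v_0$ in the arc supporting $a$, and define a homomorphism
$V\to S$ as follows. Send the line groups of the arc to distinct $\varsigma_j$. For
each state they occupy an interval of indices. Send an adjacent interval of the same
length to the inverses of these, in reverse order. Kill $A$ and all other line groups.
Every name maps to 1, and so does the $r_1$th derived subgroup. Up to a common
conjugation, the $y_e$ of the arc map into the image of the $\varsigma_j$ under a fixed
automorphism of their abstract free product, which conjugates each factor by an
element of the preceding ones. So Lemma \ref{solvable}(1) applies again, by the choice
of $r$. This proves (G).

\emph{Step 2: the space.}
Glue copies of the cross-section of $P$ at $\ff$, indexed by $G_\ff\times E$, according
to this action. For the top face take the disjoint union over all rules. Each component
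of the resulting space $Z_\ff$ is covered by the building. By (G) it has no essential
loop of length at most $2\pi/\sigma_\ff$, so it is $CAT(\sigma_\ff^2)$. Therefore the
corresponding union of copies of $P$ is negatively curved at the cone point, by
Berestovskii's theorem \cite[II.3.14]{BH}. At other points it is locally a hyperbolic
building or a warped product over a building, and is negatively curved by \cite{Da,AB}.

Take one copy of $\partial P$ for each rule, join them at their top vertices, and
attach to each a copy of $P$ for every $n\in E$. The spaces just described are the
local developments of a complex of groups over this complex. Its groups are $G_\ff$ at
vertices and $E$ on edges, and are trivial elsewhere. By
\cite[III.$\mathcal G$.2.15]{BH} it is developable. So $\Gamma(V)$ acts, with these
stabilizers, on a space $\cX$ which is $CAT(-1)$ after rescaling.

The 3-cells of $\cX$, or \emph{chambers}, are indexed by a rule and a pair
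$(\gamma,n)\in\Gamma(V)\times E$. The 2-cell of type $v$ in this chamber has the
\emph{label} $\gamma p_v(n)$, where $p_v(n)$ is now computed from a fixed vertex of the
top face. Chambers are convex, since $\cX$ folds onto $P$.

The Borel construction gives the stated $K(\Gamma(V),1)$. The chambers with $n=0$
contribute $K(V,1)\cup_\Theta\Theta^+$, up to homotopy, and each other orbit of
chambers adds a 3-cell.

\emph{Step 3: routes.}
Choose $\varepsilon_0$, small in terms of $P$, so that every set of diameter at most
$\varepsilon_0$ lies in the open star of a vertex. Suppose that chambers
$c=(\gamma,n)$ and $c'=(\gamma',n')$ share a vertex of type $\ff$. The labels of their
2-cells at that vertex differ by one letter from $G_\ff$. This gives a word of bounded
count for $\gamma^{-1}\gamma'$, a \emph{transition}. We call it tame if $n$, $n'$ and
the letter are tame.

Chambers with two common vertices share an edge or a 2-cell. So by (G) any two
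transitions for the same pair differ by a tame diagram with boundedly many edges. A
bounded closed chain of transitions at one vertex is filled in the same way, using one
cell from $G_\ff$.

Let $x\in c$ and $x'\in c'$ be $\varepsilon_0$-close, with a tame transition. If
$[x,x']$ passes through a vertex then it lies in $c\cup c'$. Otherwise $c'=ca$ with $a$
short, and $[x,x']$ is covered by the chambers of minimal galleries from $c$ to $ca$.
Near a vertex this holds because a geodesic missing the cone point projects to a
geodesic of length less than $\pi/\sigma_\ff$ in $Z_\ff$. By (G), in either case the
midpoint lies in a chamber with tame transitions to $c$ and $c'$.

A \emph{route} is a sequence of points, consecutive ones within $\varepsilon_0/10$,
together with chambers containing them and transitions between these. Let $o$ be the
vertex fixed by $V$. A word $p$ representing $g$ gives a tame route from $o$ to $go$,
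whose number of points is proportional to $\#p$.

Replace alternately the odd and the even points by the midpoints of their neighbours.
Compare with the points which divide $[o,go]$ evenly. By convexity of the metric, the
distances $d_i$ to these satisfy $d_i'\leq(d_{i-1}+d_{i+1})/2$. So, given
$\varepsilon$, after a number of steps depending only on $\#p$ the route is within
$\varepsilon$ of $[o,go]$. It is still tame. Its word differs from $p$ by a tame
diagram whose number of edges is computably bounded in terms of $\#p$.

\emph{Step 4: (F1), (F4) and (F5).}
Discarding points gives a tame route with a bounded number of points per unit length.
If $g\in V$ the whole route lies near $o$, and its word becomes one $V$-letter. This
gives (F4), and shows that $X$ is quasi-isometric to $\cX$. So (F1) holds.

If $g=1$ we obtain a tame diagram for $p$, with boundedly many edges when $\#p$ is
bounded. By hyperbolicity, a closed word of large count has a subword of bounded count
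which (F4) shortens. Dehn's algorithm now gives (F5).

\emph{Step 5: (F2).}
An element which moves a point by less than $\varepsilon_0$ fixes a nearby vertex. So
every element is loxodromic or fixes a vertex. A nontrivial element $u$ fixes no 2-cell.
By malnormality it does not fix two edges at a tile vertex, and every edge has a tile
vertex as one end. So its fixed set has bounded diameter, and $u$ moves all points
outside a bounded neighbourhood of that set by at least $\varepsilon_0$. In a
$CAT(-1)$ space this bounds the Gromov products in (F2).

It follows that the product of two such elements with distant fixed sets is
loxodromic. Hence a subgroup with no loxodromic element has bounded orbits, and fixes a
vertex.

\emph{Step 6: (F3).}
Choose $\varepsilon\ll\varepsilon_1\ll\varepsilon_0$. If $[x,y]$ and $[x',y']$ have a
long overlap in $X$, the corresponding geodesics in $\cX$ are $\varepsilon$-close along
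a long segment. Take tame routes within $\varepsilon$ of them.

Suppose that some point of the segment is at least $\varepsilon_1$ from the
1-skeleton. Then chambers of the two routes share a 2-cell, whose label is at tame
distance from both $x$ and $x'$.

Otherwise the segment follows an edge path, and so it passes a tile vertex between two
distinct edges, of types $e$ and $e'$. Near the midpoint of each of these edges the
chambers of both routes contain that edge. Comparing labels gives an equation
$y_e(n)g'=g\,y_{e'}(n')$ in the tile. Here $g$ and $g'$ are tame, being products of
transitions along the two routes. Since the edges are distinct, Lemma \ref{solvable}(2)
bounds $n$. So $x^{-1}x'$ is tame.
\end{proof}

\section{The program}

We now write the program. By Kleene's recursion theorem it may use its own index, and
so it may compute the rules of Lemma \ref{machine} and the data of \S5. To find a word
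$\omega(\xi)$ it simulates finitely many of its own steps.

The program chooses \emph{relators} of levels 1 and 2 in stages $n=0,1,\dots$. For
admissible $A$, let $\Gamma_1^n(A)$ be the quotient of $\Gamma_1^0(A)$ by the relators
of level 1 chosen before stage $n$. Let $V(A)$ be the quotient by all of them.

Fix a nontrivial torsion-free hyperbolic group $\Pi$ with property $(T)$, such as a
torsion-free cocompact lattice in $Sp(2,1)$. For each generator $g$ of
$\Gamma(V(A))*\Pi$ put
\[ \rho_g=g^{-1}\,b_1b_2^{n_{g,1}}\cdots b_1b_2^{n_{g,h}}. \]
The exponents are distinct integers in an interval $[M,2M]$, with the same sum for
each $g$. These words form a $(2,10M,T)$-family in
$\Gamma(V(A))*\Pi*F(b_1,b_2)$, with $T\geq hM$, since a subword $b_1b_2^nb_1$ determines
its position. For $h$ large, let $\Gamma_2^0(A)$ be the quotient. It is framed, with
main vertex group $V(A)$. Define $\Gamma_2^n(A)$ as at level 1, and let $A^+$ be the
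quotient by all relators of level 2. It is generated by $b_1,b_2$.

There is also an \emph{empty input} $\varnothing$. For it we take $A$ to be free,
impose only the name relations of roots, and replace $\Gamma(V)$ by the free product of
$V$ and the tiles. Enlarging the data, we may assume that they serve for this input
too. Put
\[ A_0=\varnothing^+,\qquad A_{d+1}=A_d^+. \]

The program will announce only chosen relators and names of roots, rewritten in
$b_1,b_2$ by means of the $\rho_g$. So all these groups are admissible, with
$b_1,b_2$ as their two generators. There are epimorphisms $A_d\to A_{d+1}$ preserving
these generators. Let $H$ be the direct limit. Then $H$ is admissible and $H^+=H$. The
\emph{inputs} are $\varnothing$, $A_0,A_1,\dots$ and $H$, in this order. These
definitions make sense even if the program stalls at some stage.

Let $J$ be obtained from $\Theta^+$ by attaching a 2-cell $W(0)$ for each rule, wedging
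on a finite $K(\Pi,1)$ and two circles $b_1,b_2$, and attaching the 2-cells $\rho_g$.
Let $K$ be obtained from $J$ by adding a loop $t$ and two 2-cells $tb_it^{-1}=a_i$.
This is a finite complex.

A \emph{proof} of a word, at stage $n$, is a van Kampen diagram for it over the
relators of $\pi_1K$, the name relations, and the relators already chosen. Its size is
the total length of its cells. The existence of a proof of given size is decidable.

\subsection*{Costs}
Let $\theta_1$ and $\theta_2$ be distortion constants for $\Gamma_1^0(A)$ and
$\Gamma(V)$, with all costs equal to 1. Put $L_1=128\theta_1\theta_2$. In
$\Gamma(V)*\Pi*F(b_1,b_2)$ give the letters of $\Gamma(V)$ the $\alpha$-cost $L_1$, and
the other generators the cost 1. By the normal form, this free product has distortion
constant $\theta_2/L_1$.

We shall apply Lemmas \ref{perturb} and \ref{raise} repeatedly, beginning with the
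family $\rho_g$. We choose the numbers $\varepsilon$ so that the product of all the
factors $1+\varepsilon$ is at most 2. So at every stage the program has costs
$\alpha_i,\beta_i$ for level $i$, with distortion constants at most $2\theta_1$ and
$2\theta_2/L_1$. It maintains the following conditions.
\begin{enumerate}
\item[(I1)] $\alpha_2(b_1)=\alpha_2(b_2)=1$, and $\alpha_1=\beta_2$ on the light
$V$-letters.
\item[(I2)] If the size of $\xi$ is less than the step of the next announcement, then
the length of $\omega(\xi)$ is at most its $\beta_1$-cost.
\end{enumerate}

To announce a word $w$ it proceeds as follows. Lemma \ref{raise} at level 1, with $b$
one more than the length of $w$, gives a number $a$. Lemma \ref{raise} at level 2, with
this $a$ as its $b$ and with $N=1$, gives a threshold $N_2$. Level 1, with $N=N_2$,
then gives a threshold $N_1$. The program adopts the new costs, and waits until after
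step $N_1$ before announcing $w$. By Lemma \ref{machine}(4) this preserves (I1) and (I2).

The program also keeps an increasing integer, the \emph{horizon}. Every later
announcement comes at a step beyond the horizon. Every later relator has $T$ greater
than twice the horizon plus 2.

\subsection*{Bounds on proofs}
Suppose that the groups involved have the computed data. Given a relation of level 2,
(R) reduces it to relations of $V$, and (R) at level 1 reduces these to relations of
$A$. If the original relation is a word of length $L$ in $b_1,b_2$, then by (I1) and
(I2) the new ones have length at most
\[ 16\cdot2\theta_1\cdot(2\theta_2/L_1)\,L=L/2. \]
Conjugating by $t$, we read them as relations of level 2 for the previous input, and
repeat. The process ends because the lengths halve.

From the current data the program can therefore compute a number $\Psi(L)$ which
bounds the sizes of all words and diagrams arising in this way from a relation of
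either level of length at most $L$, and the size of the assembled proof. We take
$\Psi(L)$ also to bound the words obtained by applying (U) at level 2 and then at
level 1. Whenever the program evaluates $\Psi(L)$, it raises the horizon to at least
this value.

\subsection*{Stage $n$}
Enumerate the roots, and the triples $(i,u,v)$ in which $u,v$ are words in the
generators of level $i$. The program evaluates $\Psi(n)$ and takes the $n$th triple.
With the current data $C,f$ of level $i$, it searches for either of the following.
\begin{enumerate}
\item[(a)] A proof of a nontrivial element of the free group $F(u,v)$; or proofs that
one word of level $i$ conjugates both $u$ and $v$ to words in the generators of the
main vertex group.
\item[(b)] A \emph{certificate}. This consists of noncommuting elements $g_0,u_0$ of
the $r_1$th derived subgroup of $F(u,v)$ and an integer $j$, subject to the following
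condition. Put $g=g_0^{2^j}$, let $m_0$ and $m_1$ be the lengths of the words $g_0$ and
$g$, and let $j_0$ be given by Lemma \ref{relator} for $g$ and $u_0$. Consider the
finitely many equations
\begin{gather*}
g=p,\qquad\text{where }\#p\leq C(m_0+2Cj+1)\text{ and }|p|\leq f(m_1),\\
u_0g^{l}u_0^{-1}=g^{\pm l},\qquad\text{where }1\leq l\leq j_0,
\end{gather*}
and let $L$ bound their lengths. None of them may have a proof of size at most $\Psi(L)$.
\end{enumerate}

In case (b) the program chooses the relator $\rho$ of Lemma \ref{relator}, formed from
$g$ and $u_0$. It takes $h$ so large that Proposition \ref{inherit} and Lemma
\ref{perturb} apply and the horizon is respected. It updates the data and announces
$\rho$. In both cases it then announces the name of the $n$th root.

\begin{lemma}\label{sound}
For every input, the groups $\Gamma_i^n$ are framed, with the data and distortion
computed by the program, and each relator forms a small cancellation family at the
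stage when it is chosen.
\end{lemma}

\begin{proof}
We use induction on the input, then on $i$, then on $n$. Suppose that a certificate is
used at stage $n$, and that one of its equations holds in $\Gamma_i^n$.

Carry out the reduction which defines $\Psi$. The relations of $V$ and $A$ which arise
hold in limit groups already covered by the induction. (A relation of $H$ is a relation
of some $A_d$, and for the empty input $A$ is free.) Their counts are below the
horizon, so by (C1) they hold at stage $n$ for those groups. The letters $\omega(\xi)$
which arise have size below the horizon, so (I2) applies to them. Thus the reduction is
valid, and gives a proof of size at most $\Psi(L)$. This is a contradiction.

So none of the equations holds. By (F4), $d(1,g)>m_0+2Cj+1$. Let $\ell$ denote stable
translation length. In a $C$-hyperbolic space
$d(1,x^2)\leq d(1,x)+\ell(x)+2C$, and therefore
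\[ d(1,g)\leq m_0+\ell(g)+2Cj. \]
Hence $\ell(g)\geq1$, and Lemma \ref{relator} applies. The rest follows from
Proposition \ref{inherit} and Lemmas \ref{perturb} and \ref{raise}.
\end{proof}

In particular $A\leq V(A)\leq A^+$ for every input. For $A=H$ this shows that
$b_i\mapsto a_i$ defines an injective endomorphism $\varphi$ of $H=H^+$. Put
$G=H*_\varphi$. Every word which has a proof is trivial in $G$.

\begin{lemma}\label{nostall}
Every stage terminates.
\end{lemma}

\begin{proof}
Suppose that stage $n$ does not. Then $\Gamma=\Gamma_i^n(H)$ is $V(H)$ or $H$, and so
embeds in $G$. Each of its relations has a proof, by the reduction above. Since the
search (a) fails, $u$ and $v$ freely generate a subgroup $\Phi$ of $\Gamma$ which is not
conjugate into the main vertex group. Nor is it conjugate into a solvable one.

Suppose that the $r_1$th derived subgroup of $\Phi$ has no loxodromic element. By (F2)
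the set of vertices which it moves by at most 1 is nonempty and bounded. This set is
$\Phi$-invariant, so $\Phi$ is conjugate into a vertex group, a contradiction.

So that derived subgroup contains a loxodromic element $g_0$. It also contains some
$u_0$ not commuting with $g_0$. As $d(1,g_0^{2^j})$ grows exponentially with $j$, for
large $j$ all the equations in (b) are false in $\Gamma$. They are then false in $G$
and have no proofs. So the search (b) succeeds.
\end{proof}

\section{Proofs of the main theorems}

\begin{proposition}\label{aspherical}
The finite complex $K$ is a $K(G,1)$.
\end{proposition}

\begin{proof}
Let $\cB$ be the wedge of two circles with one 2-cell for each announced word. Let $A$
be an input other than $\varnothing$. Choose a $K(A,1)$ complex $Y$ containing $\cB$,
with the circles representing $a_1,a_2$.

Form $Q$ from $\Theta$ by attaching a 2-cell $W(n)$ for each arrow and a 2-cell
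$\nu(\xi)$ for each root. We change these cells by multiplying them by conjugates of
others. First replace the cell of the return arrow on each cycle by the product of the
cells around that cycle. Its boundary is $w_\tau$. By Lemma \ref{machine}(2) these new
cells form a copy of $\cB$.

Next, working outwards from the roots, replace the cell of the arrow leaving each
non-root $\xi$ by the name relation of $\xi$. For a return arrow this may use a cell of
$\cB$, so we treat the components with cycles first. Each cell is changed once, using
finitely many others.

Thus $Q$ is homotopy equivalent, relative to $\Theta$, to the union of $\Theta$, $\cB$
and the name cells. The resulting map $\cB\to Q$ uses only $\Theta$ and the arrow cells.
By (C2), the homotopy pushout $Y\cup_\cB Q$ is a $K(\Gamma_1^0(A),1)$.

Attach the relators of level 1. By Lemma \ref{sound} and (C2) we obtain a $K(V(A),1)$.
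Now apply Proposition \ref{prism}. Since $K(V(A),1)$ is aspherical, the disc in it
bounded by $y_1(n)\cdots y_{2k}(n)$ may be taken to consist of the cells $W(n)$ and
$W(0)$ and a homotopy in $\Theta$. So each 3-cell cancels the corresponding 2-cell
$W(n)$, for $n\neq0$. After this cancellation $\cB$ maps to $J$.

Add $K(\Pi,1)$, the circles $b_1,b_2$, the cells $\rho_g$ and the relators of level 2.
The result is a $K(A^+,1)$. Its cells outside $Y$ and $J$ are the names of roots and the
chosen relators. Each of these is announced exactly once, by Lemma \ref{nostall}, and
its attaching map is homotopic in $J$ to the announced word in $b_1,b_2$. Therefore
\[ K(A^+,1)\simeq Y\cup_\cB J\cup\cB, \]
where the last copy of $\cB$ is attached along the circles $b_1,b_2$.

In the same way $K(A_0,1)\simeq J'\cup\cB$, where $J'\subset J$ omits the cylinders and
the cells $W(0)$. Let $J_d$ be a chain of $d$ copies of $J$, in which the circles $b_i$
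of each copy are joined to the circles $a_i$ of the next. By induction,
\[ K(A_d,1)\simeq J'\cup J_d\cup\cB. \]
Since $J'\subset J$ and $\cB$ maps to $J$, the inclusion of $J_d$ as the middle of
$J_{d+2}$ factors, up to homotopy, through this aspherical space. The infinite cyclic
cover of $K$ is the union of such chains. Hence $K$ is aspherical.

The relations of $\pi_1K$ hold in $G$. Conversely, the announced words in $a_1,a_2$ are
trivial in $\pi_1J$. Conjugating by $t$, all chosen relators and names of roots are
trivial in $\pi_1K$. All name relations follow from these and the arrow relations. By
induction on $d$, the relations of $A_d$ hold between $b_1$ and $b_2$ in $\pi_1K$. So
$\pi_1K\cong G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (3) is Proposition \ref{aspherical}. In particular $H$ is torsion-free. By (C1), a
nontrivial generator of $\Pi$ remains nontrivial in $H$. So the image of $\Pi$ is
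infinite, and it has property $(T)$. This proves (2).

For (1), use word length in $b_1,b_2$. We first claim that
\[ \|x\|\leq\tfrac12\|\varphi(x)\|\qquad\text{for all }x\in H. \]
Let $p$ be a shortest word for $\varphi(x)$, and take $n$ at least its length. At stage
$n$ the horizon is at least $\Psi(n)$. By (C1), $p$ already represents an element of
$V(H)$ in $\Gamma_2^n(H)$. The word given by (U) at level 2 likewise represents an
element of the main vertex group of $\Gamma_1^n(H)$. Applying (U) at level 1, with (I1)
and (I2), proves the claim.

Suppose that $\Phi\leq H$ is free of rank 2. Some stage treats a pair of words of level
2 representing a basis of $\Phi$. Case (b) does not occur at that stage, since the
relator chosen would be a nontrivial element of $F(u,v)$. So $\Phi$ is conjugate into
$V(H)$. The same argument at level 1 shows that it is conjugate into $\varphi(H)$. Thus
$\Phi$ is conjugate to $\varphi(\Phi')$, for a free subgroup $\Phi'$ of rank 2. Put
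\[ \mathrm{gr}(\Phi)=\limsup_{R\to\infty}\tfrac1R\log\#\{x\in\Phi:\|x\|\leq R\}. \]
This number is invariant under conjugation, positive, and at most $\log3$. The claim
gives $\mathrm{gr}(\Phi')\geq2\,\mathrm{gr}(\Phi)$. Repeating the argument gives a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The group $G$ is of type $F$. It is not amenable, since it has an infinite subgroup with
property $(T)$. The kernel of $G\to\Z$ is an ascending union of copies of $H$, and so
has no noncyclic free subgroup. The commutator subgroup of a noncyclic free subgroup of
$G$ would be such a subgroup.
\end{proof}

\section{Low dimensions}

Our construction does not give a group of small dimension. The tiles contain nilpotent
groups of large Hirsch length, which are needed for the girth condition (G).

In particular we have not decided whether there is such a group with a finite aspherical
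2-complex, or one which is the fundamental group of a compact aspherical 4-manifold.
These are the cases of most interest in \cite{DH}. Theorem \ref{A} shows that a positive
result there would have to use the low dimension, and not only finiteness and
asphericity. Nor do we know whether $G$ is good in the sense of Freedman and Quinn, or
whether there is a \emph{closed} aspherical manifold for which the Tits alternative fails
in this way.

\end{document}
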